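\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Cn}{\mathcal{C}^n}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Ut}{\widetilde{U}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\codim}{codim}

\title{The Picard rank conjecture for Hurwitz spaces with ordered branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

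\begin{document}

\begin{abstract}
The Hurwitz space of genus $g$, degree $d$ covers of the line with ordered simple branch points and one fibre of arbitrary type has trivial rational Picard group for all $g$ and all $d\geq5$. This is false for $d=4$.
\end{abstract}

\maketitle

\section{Introduction}

The Hurwitz space $\HH_{g,d}$ of simply branched degree $d$ covers of $\PP^1$ by curves of genus $g$ is the classical link between configurations of points on a line and the moduli of curves. In many applications the branch points are numbered. The resulting space $\HH^o_{g,d}$ is finite and \'etale over $\MM_{0,2g+2d-2}$, and is the one that Harris and Mumford~\cite{HM} compactified by admissible covers. This paper concerns its Picard group.

The Picard rank conjecture asserts that $\Pic_\QQ(\HH_{g,d})=0$. It was proven for $d>2g-2$ in~\cite{Moc,DE}, for $d\leq5$ by Deopurkar and Patel~\cite{DP}, and for $d\geq g$ by Mullane~\cite{Mul}. Landesman and Levy~\cite{LL} obtained it for $g$ large with respect to $d$, Ma~\cite{Ma} gave an explicit range, and Wen~\cite{Wen} has recently settled all $g$ and $d$. Picard groups can grow in finite covers, and much less is known once branch points are marked. Mullane treats the space $\HH^+_{g,d}$ with one marked branch point for $d>g$. Landesman and Levy~\cite{LL2} compute the part of the homology of ordered Hurwitz spaces belonging to Young diagrams whose first row is long with respect to $d$ (see also~\cite{HMW}).

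We mark every branch point and allow one fibre of any type. For a partition $\mu=(\mu_1,\dots,\mu_m)$ of $d$, let $\HH^o_{g,\mu}$ parameterise genus $g$ covers $f:C\to\PP^1$ with $f^*\infty=\sum\mu_kp_k$ and simple branching over $\CC$, with the poles and the branch points numbered, up to affine transformations of the target. Our main theorem is as follows.

\begin{thm}\label{thm:main}
For every $g\geq0$, every $d\geq5$ and every partition $\mu$ of $d$,
$$\Pic_\QQ(\HH^o_{g,\mu})=0.$$
Moreover, any smooth compactification $X$ of $\HH^o_{g,\mu}$ has $H^1(X,\QQ)=0$, and $H^2(X,\QQ)$ is spanned by the boundary divisors.
\end{thm}

For $\mu=(2,1^{d-2})$ the space $\HH^o_{g,\mu}$ is a finite \'etale cover of $\HH^o_{g,d}$, and hence of $\HH^+_{g,d}$ and $\HH_{g,d}$. This gives the following, where $\overline{\HH}^o_{g,d}$ is the normalised space of admissible covers~\cite{ACV}.

\begin{cor}\label{cor:main}
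For all $g\geq 0$ and $d\geq5$, the Hurwitz space of simply branched covers with any number of marked branch points has trivial rational Picard group. Further, $\Pic_\QQ(\overline{\HH}^o_{g,d})=H^2(\overline{\HH}^o_{g,d},\QQ)$ is spanned by boundary divisors.
\end{cor}

The bound on the degree in Theorem~\ref{thm:main} is optimal, although there are only finitely many exceptions below it.

\begin{thm}\label{thm:small}
The group $\Pic_\QQ(\HH^o_{0,(2,2)})$ has rank one. For $2\leq d\leq4$, the conclusions of Theorem~\ref{thm:main} hold for all but finitely many $(g,\mu)$.
\end{thm}

We do not list the exceptions. In particular $\Pic_\QQ(\HH^o_{g,d})$ remains undetermined for $d=3,4$ and finitely many $g$.

The proof is an induction on the number of branch points, modelled on the computation of $H^2(\overline{\MM}_{g,n})$ by Arbarello and Cornalba~\cite{AC}. It starts in genus at most two. Following Mullane, we view a cover as an exact differential on a pointed curve, so that the unordered space is open in a projective bundle. Numbering the zeros of the differential gives a singular finite cover of this bundle. Its cohomology is controlled by the Lefschetz theorem, and we show that the additional classes created by the singularities come from the boundary.

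For the inductive step we send one branch point to infinity. A class that vanishes on all the resulting spaces is detected by a cocycle with values in $H^0$ and $H^1$ of smaller Hurwitz spaces. This uses a complex of arcs in the tradition of Harer~\cite{Har} and Ellenberg, Venkatesh and Westerland~\cite{EVW}, in the form considered by Wen~\cite[\S3]{Wen}. We solve the cocycle equations directly for $g\geq3$. In the one case where the Lefschetz theorem falls short, $(g,d)=(2,5)$, we solve enough of them to reduce to a single marked branch point. Theorem~\ref{thm:main} uses neither homological stability nor any known case of the Picard rank conjecture.

In \S\ref{sec:setup} we set up the spaces and prove the irreducibility statements that we need. The compactification in low genus is studied in \S\ref{sec:low} and used in \S\ref{sec:h1} to compute $H^1$. Theorem~\ref{thm:main} is proven in \S\ref{sec:pic} and Theorem~\ref{thm:small} in \S\ref{sec:small}.

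\section{Tethers and ordered Hurwitz space}\label{sec:setup}

We work over $\CC$, regard moduli spaces as stacks, and take cohomology with rational coefficients. Call a smooth space $X$ \emph{boundary generated} if $W_1H^1(X)=0$ and $W_2H^2(X)=0$, where $W$ is the weight filtration. As $W_qH^q(X)$ is the image of the cohomology of any smooth compactification, this is the second assertion of Theorem~\ref{thm:main}, and it implies the first. We use freely that $W_qH^q$ of a rational homology manifold surjects onto $W_qH^q$ of an open subset or of a $\CC^*$-bundle over it.

\subsection{The framed space}
Fix $g$ and $\mu$ with $d\geq2$, and put
$$n=2g-2+d+m,\qquad e=n-d+1=2g+m-1.$$
If $f$ has a pole of order at most $\mu_k$ at $p_k$, the coefficient of $z^{-\mu_k}$ is an element $a_k(f)\in(T_{p_k}C)^{\otimes\mu_k}$. Let $U$ be the space of tuples $(C,p_k,v_k,f,x_i)$ in which $f$ has polar divisor $\sum\mu_kp_k$, the tangent vectors $v_k$ satisfy $v_k^{\mu_k}=a_k(f)$, and the zeros $x_1,\dots,x_n$ of $df$ are simple with distinct values $t_i=f(x_i)$. The symmetric group $\Sym_n$ permutes the \emph{labels} $1,\dots,n$, and $A=\prod\ZZ/\mu_k$ rotates the $v_k$. For $N=\operatorname{lcm}(\mu_k)$, the group $\Aff=\CC\rtimes\CC^*$ acts by $(f,v_k)\mapsto(s^Nf+c,s^{N/\mu_k}v_k)$. For $n\geq2$ the space $U$ is a finite \'etale cover of $\HH^o_{g,\mu}\times\CC\times\CC^*$, so it is enough to show that $U$ is boundary generated.

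The $v_k$ amount to a numbering of the sheets near $+\infty$ for which the monodromy at infinity is a fixed permutation $\pi$ of cycle type $\mu$. Thus $U$ is a finite cover of the ordered configuration space $\Conf_n$ of $\CC$. Its fibre is the set of $n$-tuples of transpositions that generate $\Sym_d$ and have product $\pi$.

\begin{lem}\label{lem:conn}
The space $U$ is connected.
\end{lem}

\begin{proof}
The braid group acts transitively on these tuples~\cite{Klu}. View a tuple as a connected graph with $n$ edges on the set of sheets. If two edges meet, the cube of a half twist exchanging the corresponding branch points fixes the tuple. So the stabiliser surjects onto $\Sym_n$, and the pure braid group is transitive.
\end{proof}

Hence $U$ is aspherical and $\Gamma=\pi_1(U)$ is the stabiliser of a tuple in the pure braid group. Fix a cover in $U$, a disc $\DD$ containing the $t_i$, and a base point on $\partial\DD$. The boundary circles of $S=f^{-1}(\DD)$ correspond to the cycles of $\pi$. Lifting braids gives a homomorphism from $\Gamma$ to the mapping class group $\Mod(S)$, in which the boundary is fixed pointwise.

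\subsection{Tethers and words}
A \emph{tether} is an isotopy class of arcs from the base point to one of the $t_i$. Its \emph{letter} is the pair $(i,\tau)$, where $\tau$ is the monodromy around $t_i$ along the tether. A \emph{system} $\sigma$ consists of $p$ tethers with distinct end points that meet only at the base point. They are ordered there, and so spell a \emph{word} $w=((i_1,\tau_1),\dots,(i_p,\tau_p))$ with distinct labels. Removing a neighbourhood of $\sigma$ from $\DD$ leaves a disc with $n-p$ branch points and boundary monodromy
$$\pi_w=\tau_p\cdots\tau_1\pi.$$
Let $S_\sigma\subset S$ be its preimage. Forgetting a tether deletes a letter of $w$ and attaches a band to $S_\sigma$.

For any word $w$ let $m(w)$ be the number of cycles of $\pi_w$, and define the \emph{genus} $g(w)$ by $n-p=2g(w)-2+d+m(w)$. A letter appended to $w$ either \emph{merges} two cycles of $\pi_w$ and preserves the genus, or \emph{splits} a cycle and lowers the genus by one. Call $w$ \emph{admissible} if $g(w)\geq0$. Subwords of admissible words are admissible, and an admissible word of length less than $e$ can be extended by an admissible letter with any unused label.

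By Lemma~\ref{lem:conn}, the $\Gamma$-orbits of systems with $S_\sigma$ connected correspond bijectively to admissible words. The stabiliser of $\sigma$ is $\pi_1(U_w)$, where $U_w$ is the framed space of genus $g(w)$ and monodromy $\pi_w$ on the remaining labels. We call $U_w$ a \emph{piece} of $U$ and write $S_w$ for $S_\sigma$. A piece has the same degree $d$, and its value of $e$ is $e-p$.

\begin{lem}\label{lem:ext}
Let $w$ be a word of length $p\geq2$ with $g(w)=g-p$. Deleting a letter of $w$ merges a pair of cycles of $\pi_w$, and some pair of cycles does not arise in this way. If $\gamma$ merges such a pair, then $g(w\gamma)=g-p$, and every subword of $w\gamma$ of length $p$ other than $w$ has genus $g-p+1$.
\end{lem}

\begin{proof}
Deleting a letter multiplies $\pi_w$ by a transposition and leaves $m+p-1$ cycles, so it merges a pair. There are $\binom{m+p}2>p$ pairs. The letter $\gamma$ is still merging after any one letter of $w$ is deleted.
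\end{proof}

\begin{lem}\label{lem:graph}
Allow only letters with labels in a given set of at least three labels.
\begin{enumerate}
\item If $m\geq3$, the graph of merging letters, joined when they form a word of genus $g$, is connected.
\item If $e\geq2$, the graph of admissible letters, joined when they form an admissible word, is connected.
\end{enumerate}
\end{lem}

\begin{proof}
Letters with distinct labels that merge different pairs of cycles are joined. This gives (1), and (2) for $g=0$. For $g\geq1$, two letters with distinct labels are joined or, by Lemma~\ref{lem:ext}, have a common neighbour.
\end{proof}

\subsection{Collisions of branch points}
Let $\Ut\supset U$ be the smooth space in which the zeros $x_i$ may be multiple and the $t_i$ need not be distinct. The complement of $U$ consists of the divisors $T_{ij}=\{x_i=x_j\}$ and the closures $D_{ij}$ of the loci $\{t_i=t_j,\ x_i\neq x_j\}$. The function $t_i-t_j$ has divisor $3T_{ij}+D_{ij}$.

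Compare the monodromies at the two ends of an arc from $t_i$ to $t_j$. The arc is \emph{nodal}, of \emph{type $T$} or of \emph{type $D$} according as they are equal, share one sheet, or are disjoint. Contracting the arc shows that the components of $T_{ij}$ and $D_{ij}$ correspond to the $\Gamma$-orbits of arcs of types $T$ and $D$.

\begin{lem}\label{lem:irr}
For $d\geq4$ the divisors $T_{ij}$ and $D_{ij}$ are non-empty and $T_{ij}$ is irreducible. For $d\geq5$ the divisor $D_{ij}$ is irreducible.
\end{lem}

\begin{proof}
Take $\{i,j\}=\{1,2\}$ and induct on $e$. For $e=0$ the covers are polynomials, determined up to a constant by the $x_i$, and $T_{12}$ is linear. On $D_{12}$ normalise $x_1=0$ and $x_2=1$. The equation becomes $\int_0^1z(1-z)\prod_{i\geq3}(z-x_i)\,dz=0$. It is symmetric and of degree one in each variable, so it can only factor as $\prod(a+bx_i)$. This does not happen, as the moments $1/((j+2)(j+3))$ are not in geometric progression. Non-emptiness for all $e$ follows, since $U$ has a piece with $e=0$.

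Let $e\geq1$ and fix one of the two types. Given an arc of this type, choose a tuple in which it joins the first two entries. Extend these two edges to a spanning tree, and move an edge outside the tree to the front by Hurwitz moves that leave the other entries unchanged. This places the arc in a piece $U_\alpha$, for a letter $\alpha$ whose label is not $1$ or $2$. By induction the arcs in $U_\alpha$ lie in a single orbit $[\alpha]$. If $\alpha\beta$ is admissible then $U_{\alpha\beta}$ contains such an arc, so $[\alpha]=[\beta]$. For $e\geq2$ we conclude by Lemma~\ref{lem:graph}.

For $e=1$, the admissible transpositions are $(a\ b)$ with $a,b$ in the two cycles of $\pi$. Suppose $\pi a\neq a$. There is a tuple $((a\ b),(a\ \pi a),\dots)$ whose remaining entries describe a polynomial of degree $d-1$, and so may be taken to contain an arc of our type. One Hurwitz move on the first two entries brings $(\pi a\ b)$ to the front. Three moves restore the tuple and exchange the two labels. Hence $[\alpha]$ does not depend on the label or on $a$, and likewise not on $b$.
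\end{proof}

Let $\omega_{ij}\in H^1(U)$ be the class of $d\log(t_i-t_j)/2\pi\sqrt{-1}$. The $\omega_{ij}$ are a basis of the subspace $H^1(\Conf_n)$. For $d\geq5$, Lemma~\ref{lem:irr} gives
\begin{equation}\label{eq:split}
H^1(U)=H^1(\Conf_n)\oplus H^1_0(U),
\end{equation}
where $H^1_0(U)$ consists of the classes with no residue along any $D_{ij}$. For $u\in H^1_0(U)$ let $\nu_{ij}(u)$ be its residue along $T_{ij}$. Restriction to a piece preserves $H^1_0$, and preserves $\nu_{ij}$ whenever the labels $i,j$ remain.

\section{The twisted Hodge bundle in genus at most two}\label{sec:low}

In this section and the next, $g\leq2$ and $d\geq5$. Let $M=\MM_{g,m}$. For $g=0$ we instead take $M$ to be the space of $m$ distinct points on a fixed $\PP^1$. This replaces $U$ by a $\mathrm{PGL}_2$-torsor over it, which has the same $H^1$ and $H^2$. Let $\Cn\to M$ be the $n$th fibre power of the universal curve.

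We use the following results of Arbarello and Cornalba~\cite{AC}. The group $H^1(\overline{\MM}_{g,r})$ vanishes. The group $H^2(\overline{\MM}_{g,r})$ is spanned by boundary classes for $g=0$, has the boundary classes as a basis for $g=1$, and has the boundary and $\psi$ classes as a basis for $g=2$. All $\psi$ classes of $\MM_{g,m+n}$ vanish on $U$, because $v_k$ and the second derivative of $f$ at $x_i$ are nowhere zero.

\subsection{The compactification}
Put $P=\sum p_k$ and $P_\mu=\sum\mu_kp_k$. The spaces $H^0(P_\mu)/\CC$ form a vector bundle of rank $d-g$ over $M$. As in~\cite{Mul}, the map $f\mapsto df$ embeds it in the twisted Hodge bundle with fibre $H^0(\omega_C(P_\mu+P))$. Let $R(f)$ be the degree $n$ divisor of zeros of this section. Define
$$Z=\Big\{(C,p_k,v_k,f,x_i)\ \Big|\ 0\neq f\in H^0(P_\mu)/\CC,\ \ v_k^{\mu_k}=a_k(f),\ \ \textstyle\sum x_i=R(f)\Big\}\Big/\CC^*,$$
where $v_k=0$ is now allowed. The space $Z$ is proper over $M$, contains $\Ut/\Aff$ as the locus where no $v_k$ vanishes, and has a map $h:Z\to\Cn$.

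Write $\epsilon_j$ for the $j$th elementary symmetric function. For $r\neq a$ let
$$Z_{a,r}=\{(v,x_1,\dots,x_r)\mid v^a=x_1\cdots x_r,\ \ \epsilon_{r-a}(x)=0\},$$
where the second equation is omitted if $r<a$.

\begin{lem}\label{lem:local}
Near a point at which exactly $r_k$ of the $x_i$ equal $p_k$, the space $Z$ is the product of the $Z_{\mu_k,r_k}$ and a smooth factor.
\end{lem}

\begin{proof}
The first order deformations of $(C,p_k,f)$ are given by $\mathbb{H}^1$ of the complex $df:T_C(-P)\to\OO(P_\mu)$. This map is injective and its cokernel is supported on $R(f)$. The space of such triples is therefore locally the product of the miniversal unfoldings of the germs of $f$ at the points of $R(f)$.

Away from the $p_k$ these are unfoldings of $z^{r+1}$, and numbering their critical points gives a smooth space. At $p_k$, with $a=\mu_k$ and $r=r_k$, the unfolding is $z^{r-a}+\sum_{j=-a}^{r-a-1}c_jz^j$. Here $z^{a+1}f'$ is a polynomial of degree $r$ with fixed leading coefficient, arbitrary except that it has no term in $z^a$. Its constant term is a non-zero multiple of $a_k(f)$.
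\end{proof}

In particular $Z$ is a normal local complete intersection. The complement of $\Ut/\Aff$ consists of the divisors
$$\delta_{i,k}=\{x_i=p_k\}\quad(\mu_k\geq2),\qquad \delta_{ij,k}=\{x_i=x_j=p_k\}\quad(\mu_k=1).$$
Their general points are covers of degree $d-1$, with an additional free point $p_k$ in the second case. They are irreducible by Lemma~\ref{lem:conn}.

On a local complete intersection $X$ of pure dimension, every local system $\mathcal L$ is perverse up to shift~\cite[\S5.1]{Dim}. We use two consequences. If $X$ is affine, then $H^q_c(X,\mathcal L)=0$ for $q<\dim X$. If $Y\subset X$ is closed, then $H^q_Y(X)=0$ for $q<\codim Y$.

\begin{lem}\label{lem:fibre}
Let $Z_b$ be a fibre of $Z\to M$ with curve $C$. Let $I^*\subset H^*(C^n)$ be the ideal generated by the pullback of $H^1(J)$ under the Abel--Jacobi map $C^n\to J$. For $q\leq2$ the map $H^q(C^n)\to H^q(Z_b)$ has kernel $I^q$, and it is surjective if $q<d-g-1$.
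\end{lem}

\begin{proof}
Let $L=\omega_C(P_\mu+P)$, and let $F\subset C^n$ be the fibre of the Abel--Jacobi map over $L$. The map $F\to|L|$ is finite and flat, and the preimage of any linear subspace is a local complete intersection.

We first show that $H^q(F)=H^q(C^n)/I^q$ for $q\leq2$. This is clear for $g=0$, and for $g=1$ the map $C^n\to J$ is the projection of a product. For $g=2$ its critical locus has dimension one, since it consists of tuples supported on a canonical divisor. As $n\geq8$, the preimage of a general $3$-plane in $|L|$ is smooth, and it deforms smoothly with $L$. By the Lefschetz theorem it has the same $H^q$ as $F$ for $q\leq2$. So the direct images $R^q$ of $\QQ$ on $J$ are local systems for $q\leq2$. By the decomposition theorem they are semisimple and split off. A non-trivial rank one local system on $J$ pulls back to one with cohomology only in degree $n$, by the K\"unneth formula. Hence $R^q$ is constant, which gives the claim.

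Let $\Lambda\subset|L|$ be the linear system of exact differentials, of dimension $d-g-1\geq2$, and let $\Lambda^o\subset F$ be its preimage. By the Lefschetz theorem, $H^q(F)\to H^q(\Lambda^o)$ is bijective for $q<\dim\Lambda$ and injective for $q=\dim\Lambda$. Finally $\Lambda^o=Z_b/A$. A non-trivial character of $A$ that occurs in $H^q(Z_b)$ contributes $H^q_c$ of a rank one local system on the affine open set of $\Lambda^o$ where $a_k\neq0$ for all $k$ in the support of the character. This vanishes for $q<\dim\Lambda$.
\end{proof}

The Leray spectral sequence of $\Cn\to M$ degenerates, and its local systems are semisimple. Comparing it with that of $Z\to M$ gives the following.

\begin{cor}\label{cor:leray}
The map $h^*:H^q(\Cn)\to H^q(Z)$ is surjective for $q=1$, and for $q=2$ if $d\geq g+4$. Its kernel in degree two has a filtration whose quotients embed in $H^1(M,I^1)$ and $H^0(M,I^2)$.
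\end{cor}

\subsection{The singularities}
For $r<a$ the space $Z_{a,r}$ is a simplicial toric variety. For $(a,r)=(1,2)$, $(1,3)$, $(2,3)$ and $(3,4)$ it is a weighted cone over a point, a conic, a line and a plane respectively. All of these are rational homology manifolds. The only other $Z_{a,r}$ of dimension at most three are $Z_{1,4}$ and $Z_{2,4}$.

Let $Y\subset Z$ be the closed locus where $\sum_k\dim Z_{\mu_k,r_k}\geq4$. It has codimension at least four. For $\mu_k\leq2$ and a set $I$ of four labels, let $\Sigma_{I,k}\subset Z\setminus Y$ be the smooth locus of codimension three where $x_i=p_k$ for $i\in I$. Then
$$Z^\circ=Z\setminus\Big(Y\cup\bigcup\Sigma_{I,k}\Big)$$
is a rational homology manifold.

A point of $\Sigma_{I,k}$ is a cover of degree $d-\mu_k$ whose differential vanishes to order $3-\mu_k$ at $p_k$. So $\Sigma_{I,k}$ is non-empty and connected, by Lemma~\ref{lem:irr} if $\mu_k=1$ and by Lemma~\ref{lem:conn} if $\mu_k=2$. For every set $I'$ of five labels, $Z$ also has a point with local model $Z_{\mu_k,5}$ at which $x_i=p_k$ for $i\in I'$. Indeed, this asks for a cover of degree $d-\mu_k$ with a zero of order $4-\mu_k\leq d-\mu_k-1$, and one is obtained by degenerating a polynomial piece.

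Local cohomology gives $H^1(Z)=H^1(Z^\circ)$ and an exact sequence
\begin{equation}\label{eq:loc}
0\longrightarrow H^2(Z)\longrightarrow H^2(Z^\circ)\longrightarrow\bigoplus_{I,k}H^0(\Sigma_{I,k},\mathcal L_{I,k}),
\end{equation}
where the local system $\mathcal L_{I,k}$ has stalk $H^2(Z^\circ_{\mu_k,4})$. Here $Z_{a,r}^\circ$ is the part of the local model that corresponds to $Z^\circ$.

For a finite set $L$, let $Q(L)$ be the space of functions $(c_{ij})$ on unordered pairs in $L$, modulo those of the form $c_{ij}=u_i+u_j$.

\begin{lem}\label{lem:cones}
We have $H^2(Z^\circ_{2,5})=0$. For $r=4,5$, the classes of the divisors $\{x_i=x_j=0\}$ identify $H^2(Z^\circ_{1,r})$ with $Q(\{1,\dots,r\})$.
\end{lem}

\begin{proof}
We removed a set of codimension at least three, so these groups are the intersection cohomology groups $IH^2$ of weighted cones, and are pure of weight two. Let $O$ be the open set $v\neq0$. In the coordinates $y_i=1/x_i$, the quotient $O/\CC^*$ is the complement of the coordinate hyperplanes in $\{\epsilon_a(y)=0\}\subset\PP^{r-1}$. The latter is a hyperplane or a smooth quadric threefold, so $W_2H^2(O)=0$. Hence the groups are spanned by the components of $\{v=0\}$, with relations given by $H^1(O)$. For $a=2$ each component $\{x_i=0\}$ supports the divisor of $x_i$. For $a=1$ the classes $d\log x_i$ span $H^1(O)$, and $x_i$ has divisor $\sum_j\{x_i=x_j=0\}$.
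\end{proof}

\begin{lem}\label{lem:five}
For $|L|\geq5$ the map $Q(L)\to\prod_{|I|=4}Q(I)$ is injective. Its image consists of the families whose restriction to each five element set $I'$ comes from $Q(I')$.
\end{lem}

\begin{proof}
Each class has a unique representative with $c_{1i}=0$ for all $i$ and $c_{23}=0$. It vanishes in $Q(\{1,2,i,j\})$ if and only if $c_{2i}=c_{2j}=c_{ij}$. Hence a class is zero once it vanishes on all four element sets containing two given elements.

Given a family as in the statement, the normalised representatives on the sets $\{1,2,3,i,j\}$ agree on overlaps and define a class in $Q(L)$. After subtracting it, the family vanishes on the sets $I\supset\{1,2\}$. Applying the first paragraph inside five element sets, it vanishes on all $I$ containing $1$, and then on all $I$.
\end{proof}

\begin{prop}\label{prop:base}
For $g\leq2$ and $d\geq5$ we have $W_1H^1(U)=0$. If $d\geq g+4$, then also $W_2H^2(U)=0$.
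\end{prop}

\begin{proof}
Let $z\in H^2(Z^\circ)$ and let $z_{I,k}$ be its components in \eqref{eq:loc}. If $\mu_k=2$, Lemma~\ref{lem:cones} shows that $z_{I,k}$ vanishes near a point of type $Z_{2,5}$, and hence everywhere on the connected stratum $\Sigma_{I,k}$. If $\mu_k=1$, the divisors $\delta_{ij,k}$ trivialise $\mathcal L_{I,k}$, so $z_{I,k}\in Q(I)$. The points of type $Z_{1,5}$ show that the family $(z_{I,k})_I$ satisfies the condition of Lemma~\ref{lem:five}. So after subtracting a combination of the $\delta_{ij,k}$, the class $z$ comes from $H^2(Z)$.

By Corollary~\ref{cor:leray}, in the stated cases $W_qH^q(U)$ lies in the image of $H^q(\Cn)$. The map $U\to\Cn$ factors through $\MM_{g,m+n}$ (for $g=0$, through a $\mathrm{PGL}_2$-torsor over it). By strictness, $W_qH^q(U)$ is the image of $W_qH^q(\MM_{g,m+n})$, and this image is zero.
\end{proof}

\section{On the first cohomology of Hurwitz space}\label{sec:h1}

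For $g=1$ and labels $l,l'$, let $\zeta_{ll'}\in H^1_0(U)$ be the class of the unit $f''(x_l)/f''(x_{l'})$, where derivatives are taken in a flat coordinate on $C$. It has $\nu_{ij}=u_i+u_j$, with $u_l=1$, $u_{l'}=-1$ and all other $u_i$ zero.

For $g=0$ and $c\in H^1(S)$ with value $c_k$ on the $k$th circle, let $\langle c\rangle_{ll'}\in H^1_0(U)$ be the class of $\prod_k\big((x_l-p_k)/(x_{l'}-p_k)\big)^{c_k}$. It has $\nu=0$, and for $c\neq0$ it has a non-zero residue on $Z$. Its value on a braid is the value of $c$ on the variation of an arc from $x_{l'}$ to $x_l$. So its restriction to a piece in which $l,l'$ remain is given by restricting $c$.

\begin{prop}\label{prop:h1}
Let $g\leq2$ and $d\geq5$.
\begin{enumerate}
\item Pullback identifies $H^1(\Mod(S))$ with the $\Sym_n$-invariant classes in $H^1_0(U)$ that have $\nu=0$.
\item Let $u\in H^1_0(U)$ have average zero under $\Sym_n$. If $g=2$, then $u=0$. If $g=1$, then $u$ is a combination of the $\zeta_{ll'}$. If $g=0$ and $\nu(u)=0$, then $u$ is a sum of classes $\langle c\rangle_{ll'}$.
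\end{enumerate}
\end{prop}

\begin{proof}
We have $H^1(U)=H^1(U/\Aff)\oplus\QQ\sum\omega_{ij}$. A class on $U/\Aff$ with no residues on $Z^\circ$ comes from $H^1(\Cn)=H^1(M)$, and so is invariant under $\Sym_n\times A$. As $A$ preserves each irreducible boundary divisor, it acts trivially on $H^1(U)$.

The classes in (1) therefore form $H^1(\Ut/(\Sym_n\times A))$. This quotient is the complement of the $m$ distinct irreducible divisors $a_k=0$ in the vector bundle with fibre $H^0(P_\mu)$. The $a_k$ map it to the product of the $m$ bundles $T_{p_k}^{\otimes\mu_k}$ minus their zero sections. Comparing Gysin sequences shows that this map is an isomorphism on $H^1$. The target has the rational $H^1$ of the moduli space of curves with $m$ tangent vectors, which is $H^1(\Mod(S))$.

For (2), the residue divisor of $u$ is zero in $H^2(Z^\circ)$. We have
$$h^*[x_i=x_j]=T_{ij}+\sum_{\mu_k=1}\delta_{ij,k},\qquad h^*[x_i=p_k]=\mu_k\delta_{i,k}\ \text{ or }\ \sum_j\delta_{ij,k}.$$
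So the residue divisor is a pullback plus a combination of the $\delta_{ij,k}$. By \eqref{eq:loc} and Lemmas~\ref{lem:cones} and~\ref{lem:five}, this combination is also a pullback. Hence the residue divisor is $h^*E$, where
$$E=\sum\nu_{ij}(u)[x_i=x_j]+\sum c_{ik}[x_i=p_k]$$
has average zero and lies in the kernel of $h^*:H^2(\Cn)\to H^2(Z)$. The class $u$ is determined by $E$. If $g=0$ and $\nu(u)=0$, Lemma~\ref{lem:fibre} gives $\sum_kc_{ik}=0$ for all $i$, so $u$ has the stated form.

Let $g\geq1$, and let $K_i$ be the class of the relative dualising sheaf at $x_i$. Restricting the divisor of $df$ to the section $x_i$ shows that the pullback to $Z$ of
$$R_i=\sum_{j\neq i}[x_i=x_j]-2K_i-\sum_k(\mu_k+1)[x_i=p_k]$$
is independent of $i$. Now $\Sym_n$ acts trivially on $I^1$. The non-invariant part of $I^2$ is a quotient of $H^1(C)^{\otimes2}$ tensored with the standard representation, and so has at most $n-1$ independent monodromy invariants. By Corollary~\ref{cor:leray}, the differences $R_i-R_j$ span the non-invariant part of the kernel. Thus $E=\sum u_iR_i$ in $H^2(\Cn)$, with $\sum u_i=0$.

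For $g=2$, the $K_i$ and the diagonals are independent by~\cite{AC}, so $E=0$. For $g=1$, the diagonals are independent and $K_i=K_j$, so $\nu_{ij}(u)=u_i+u_j$ and $E$ is determined by $\nu(u)$. Hence $u$ equals the combination of the $\zeta_{ll'}$ with the same $\nu$.
\end{proof}

For $u\in H^1(\Mod(S))$ we write $u(c)$ for the value on the Dehn twist about a curve $c$. We recall the following facts, which come from the lantern and chain relations (see~\cite{Kor}).
\begin{itemize}
\item For $g\geq2$, $H^1(\Mod(S))=0$.
\item For $g=1$, a class is determined by its values on the boundary circles. Its value on a curve that encloses two circles in a pair of pants is the sum of the values on these circles. Its value on a non-separating curve is one twelfth of the sum over all circles.
\item For $g=0$, a class is determined by its values on curves enclosing one or two circles.
\end{itemize}

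A nodal arc lifts to a closed curve in $S$. We call the full twist along the arc a \emph{nodal loop} about this curve. Suppose that $m\geq2$, and that $g=0$ or $d-\mu_k\geq2$. Then there is a nodal loop about a curve parallel to the $k$th circle: attach a polynomial of degree $\mu_k$ to a cover with the remaining poles, and smooth the node.

\begin{prop}\label{prop:chi}
For $g=2$ and $d\geq5$, the space $H^1_0(U)$ is spanned by a single class $\chi$ with $\nu_{ij}(\chi)=1$ for all $i,j$. It takes the value $3/5$ on nodal loops about non-separating curves, and the value $3$ on nodal loops about curves parallel to the boundary.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:h1}, a class in $H^1_0(U)$ is determined by $\nu$, which is constant. For existence we compute the Hodge class (compare~\cite{KKZ}). Let $B\supset U/\Sym_n$ be the smooth partial compactification in which at most two branch points collide. Its boundary consists of $T$, $D$ and the divisor $\Delta$ of covers whose source has one node.

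On the universal curve $\omega=\OO(R-P_\mu-P)$, and $\omega$ is trivial along the poles. So $\kappa$ is the pushforward of $\omega|_R$. The ramification divisor $R$ is finite and flat over $B$ with discriminant $T+\Delta$, as one sees from the local models $f=z^3+sz$ and $f=x+y$ on $xy=s$. Adjunction gives $2\kappa=T+\Delta$, and Mumford's formula $12\lambda=\kappa+\Delta$ gives $24\lambda=T+3\Delta$.

Write $\Delta=\Delta_0+\Delta_1+\Delta_{\rm rat}$ according as the node is non-separating, separates two curves of genus one, or cuts off a rational tail. The relation $10\lambda=\Delta_0+2\Delta_1$ in genus two~\cite{Mum} yields
$$5T+3\Delta_0-9\Delta_1+15\Delta_{\rm rat}=0.$$
So some class in $H^1(U/\Sym_n)$ has these residues. Passing to $U$ doubles all of them, and we divide by $10$.
\end{proof}

\section{On the Picard group of ordered Hurwitz space}\label{sec:pic}

\subsection{The spectral sequence}
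In this subsection $d\geq2$ is arbitrary. Let $G$ be the simplicial complex of systems $\sigma$ with $S_\sigma$ connected. The following is~\cite[Proposition 3.2]{Wen}. We include the argument, which is Harer's for non-separating arcs.

\begin{lem}\label{lem:arcs}
The complex $G$ is $(e-2)$-connected.
\end{lem}

\begin{proof}
In the complex of all systems, the link of $\sigma$ is $(n-|\sigma|-2)$-connected, also for empty $\sigma$~\cite[Proposition 7.2]{HW}. If $S_\sigma$ has $c(\sigma)$ components, put $e(\sigma)=n-|\sigma|-d+c(\sigma)$. Let $G_\sigma$ consist of the $\sigma'$ in the link with $c(\sigma\cup\sigma')=c(\sigma)$. We show by descending induction that $G_\sigma$ is $(e(\sigma)-2)$-connected.

Call a non-empty $\sigma'$ in the link bad if each of its bands joins two different components of $S_{\sigma\cup\sigma'}$. The join of two bad faces of a simplex is bad, and $G_\sigma$ consists of the simplices with no bad face. If $\sigma'$ is bad, the simplices that can be added to it without creating new bad faces form $G_{\sigma\cup\sigma'}$, and $e(\sigma\cup\sigma')\geq e(\sigma)-|\sigma'|+1$. By~\cite[Corollary 2.2]{HV}, the inclusion of $G_\sigma$ in the link is $(e(\sigma)-1)$-connected. As $e(\sigma)\leq n-|\sigma|$, the claim follows.
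\end{proof}

The action of $\Gamma$ on the augmented chain complex of $G$ gives an $\Sym_n$-equivariant spectral sequence
$$E_1^{p,q}=\prod_{w\text{ admissible},\ |w|=p}H^q(U_w),\qquad p\geq0,$$
which converges to zero in total degrees less than $e$. The differential $\partial$ is the alternating sum of restrictions, for example $(\partial u)_{\alpha\beta\gamma}=u_{\beta\gamma}-u_{\alpha\gamma}+u_{\alpha\beta}$. Let $\mathcal N^q$ be the kernel of $H^q(U)\to\prod_\alpha H^q(U_\alpha)$, the product being over admissible letters. For $e\geq3$:
\begin{equation}\label{eq:ss}
\begin{gathered}
\mathcal N^1\text{ embeds in }E_2^{2,0},\\
\mathcal N^2\text{ has a filtration whose two quotients are subquotients of }E_2^{2,1}\text{ and }E_2^{3,0}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:weights}
Restriction maps $W_2H^2(U)$ into $W_2H^2(U_\alpha)$.
\end{lem}

\begin{proof}
Let $\alpha$ have label $n$. Add the divisor $t_n=\infty$ to $\Conf_n$, and let $U^+$ be the normalisation of the result in $U$. It is smooth, and its boundary is finite \'etale over $\Conf_{n-1}$. Letting $t_n$ tend to infinity along a ray deforms $U_\alpha\to U$, inside $U^+$, to a map from $U_\alpha$ to this boundary. That map is a map of finite \'etale covers of $\Conf_{n-1}$, hence algebraic. Every class in $W_2H^2(U)$ extends to $W_2H^2(U^+)$.
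\end{proof}

\begin{lem}\label{lem:rows}
We have $E_2^{p,0}=0$ for $p\leq\min(g,3)$. For $g\geq2$, the subcomplex of $E_1^{\bullet,1}$ formed by the groups $H^1(\Conf_{n-p})$ is exact at $p=2$.
\end{lem}

\begin{proof}
Let $C(L)$ be the chain complex of all words, admissible or not, with labels in $L$. It is exact in degrees less than $|L|$, by the standard induction for injective words. Indeed, fix $l\in L$. Prefixing a letter with label $l$ shows that $C(L\setminus l)\to C(L)$ is null-homotopic. Filter the quotient by the position of $l$. The graded pieces are sums of complexes $C(L')$ shifted by $|L|-|L'|$, and by induction they have homology only in degree $|L|$.

Words of length at most $g$ are admissible. Let $z$ be a cocycle on admissible words of length $p\leq g$, and suppose $|L|\geq p+2$. An inadmissible word $w$ of length $p+1$ has $p=g$ and $g(w)=-1$. By Lemma~\ref{lem:ext}, it is the only inadmissible face of some word $w\gamma$. The identity $\partial\partial z=0$ then gives $\partial z(w)=0$. So $z$ is a cocycle on $C(L)$, and hence a coboundary.

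This proves the first statement. The second complex is the sum, over the classes $\omega_{ij}$, of the complexes of cochains on admissible words that avoid the labels $i,j$, and the same argument applies.
\end{proof}

For $d\geq5$ let $K^p=\prod_{|w|=p}H^1_0(U_w)$. By \eqref{eq:split} and Lemma~\ref{lem:rows},
\begin{equation}\label{eq:K}
E_2^{2,1}=H^2(K^\bullet)\qquad\text{for }g\geq2.
\end{equation}

\subsection{Genus two and degree five}
This is the only case with $g\leq2$ and $d\geq5$ left open by Proposition~\ref{prop:base}. Here $n\geq8$ and $e\geq4$.

\begin{lem}\label{lem:anti}
For $(g,d)=(2,5)$, the space $\mathcal N^2$ contains no non-zero class that changes sign under both transpositions $(1\,2)$ and $(3\,4)$.
\end{lem}

\begin{proof}
Call the labels $1,2,3,4$ \emph{special} and the others \emph{ordinary}. By \eqref{eq:ss} and \eqref{eq:K}, we must show that cocycles in $E_1^{3,0}$ and $K^2$ that change sign under both transpositions are coboundaries.

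Let $v$ be an admissible word of length one or two with special labels. Its \emph{link} is the graph whose vertices and edges are the admissible words obtained by inserting one or two ordinary letters in $v$. The link is connected: insertions at the end form a connected graph by Lemma~\ref{lem:graph}, and any other vertex is joined to one of these as $e\geq4$. We give a vertex $w$ the sign with which $v$ occurs in its boundary.

Let $z\in E_1^{3,0}$ be such a cocycle. It vanishes on a word unless the word has a label from each of $\{1,2\}$ and $\{3,4\}$. If $v$ has exactly one label from each, the signed values of $z$ on the link of $v$ are therefore equal to a constant $y(v)$. Then $z-\partial y$ is supported on words with three special labels. Appending an ordinary letter to such a word shows that $z-\partial y=0$.

Now let $u\in K^2$ be such a cocycle.

\emph{Words with no special label.} For every $w$, the function $\nu(u_w)$ has the form $u_i+u_j$. For $g(w)\geq1$ this follows from Proposition~\ref{prop:h1}. For $g(w)=0$, choose $\gamma$ with any unused label as in Lemma~\ref{lem:ext}. The other faces of $w\gamma$ have genus one, so the claim holds away from that label, and hence holds by Lemma~\ref{lem:five}. If $w$ has no special label, then $u_w$ changes sign under both transpositions. So $\nu(u_w)=0$, and $u_w=0$ by Proposition~\ref{prop:h1}.

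\emph{Words with one special label.} Let $v$ be a special letter, say with label $1$, and let $w$ be in its link. Then $u_w$ changes sign under $(3\,4)$, so $\nu(u_w)$ is a multiple of $\nu(\zeta_{34})$. By the previous step, the signed multiple is a constant $y$ on the link. If $g(w)=1$, then $u_w=\pm y\zeta_{34}$. If $g(w)=2$, then $u_w=0$.

We claim that $y=0$ if $g(v)=2$. This is clear if $m(v)\geq2$, as the link then contains a word of genus two. If $m(v)=1$, choose ordinary $\gamma,\gamma'$ with $g(v\gamma\gamma')=0$, so that $S_{v\gamma}$ has a circle $k$ with at least two sheets which $\gamma'$ does not split. In $U_{v\gamma\gamma'}$ take a nodal loop about $k$, with $x_3$ on the side of $k$ and $x_4$ on the other side. In $U_{v\gamma}$ the node cuts off a rational tail containing $x_3$. The holomorphic differential vanishes on this tail in the limit, so $\zeta_{34}$ is non-zero on the loop. In $U_{v\gamma'}$ the node is non-separating, so $\zeta_{34}$ is zero on the loop. The cocycle equation on $v\gamma\gamma'$ gives $y=0$.

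If $g(v)=1$, we subtract the coboundary of $y\zeta_{34}\in H^1_0(U_v)$. After doing this for all $v$, we have $\nu(u_w)=0$ for every $w$ with one special label. So $u_w=0$ unless $g(w)=0$, in which case $u_w=\langle c\rangle_{34}$ for the link above. Let $\gamma$ be the ordinary letter of $w$. Append an ordinary $\gamma'$ that merges any pair of circles except the pair merged by deleting $\gamma$. The face $v\gamma'$ has genus one and the face $\gamma\gamma'$ is ordinary, so $c$ restricts to zero on $S_{w\gamma'}$. As $S_w$ has at least three circles, $c$ vanishes on all but at most one of them. Hence $c=0$.

\emph{Words with two special labels.} Now $u_w$ restricts to zero on $U_{w\gamma}$ for every admissible ordinary $\gamma$, so $\nu(u_w)=0$. If $g(w)=0$, then for any remaining labels $l,l'$ the class $u_w-(l\,l')u_w$ has the form $\langle c\rangle_{ll'}$, and $c=0$ as before. So in every genus $u_w$ is invariant, and $u_w\in H^1(\Mod(S_w))$. It vanishes on every curve in every $S_{w\gamma}$.

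These curves suffice. If $S_w$ has at least three circles, they include each circle and a curve enclosing each pair of circles. Otherwise we may assume $g(w)=1$. Splitting a circle then gives a non-separating curve, together with the other circle if there is one. Hence $u_w=0$.
\end{proof}

\begin{lem}\label{lem:one}
For $(g,d)=(2,5)$ we have $W_2H^2(U/\Sym_{n-1})=0$.
\end{lem}

\begin{proof}
Let $x$ be the marked zero, and translate $f$ so that $f(x)=0$. The spaces $H^0(P_\mu-2x)$ form a vector bundle of rank two over $B=\MM_{2,m+1}$. The group $W_2H^2(B)$ is spanned by $\psi$ classes, which vanish on $U$. If $\mu\neq(2,2,1)$, the parts of $\mu$ are pairwise coprime. Then $A$ acts through the connected group $\CC^*$, hence trivially on cohomology. The quotient by $A$ is open in this vector bundle, and the lemma follows.

For $\mu=(2,2,1)$, our space is an open set $U_1$ in $\{a_1(f)=v_1^2,\ a_2(f)=v_2^2\}$. The linear map $(a_1,a_2)$ on $H^0(P_\mu-2x)$ is invertible away from the divisor $B_0=\{h^0(P-2x)=1\}$. Let $E\subset U_1$ be the preimage of $B_0$. Then $U_1\setminus E$ is open in the bundle of pairs $(v_1,v_2)$ over $B$, so $W_2H^2(U_1)$ is spanned by the components of $E$. The class of $B_0$ vanishes on $U_1$, so it suffices to show that $E$ has at most one component.

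The divisor $B_0$ is irreducible by Lemma~\ref{lem:conn}, since a general point is a degree three cover with a marked ramification point. At a point of $B_0$ there is a unique differential $\eta$, up to scale, with a double pole at $x$ and zeros $p_1+p_2+p_3+q$. By the residue theorem, the image of $(a_1,a_2)$ is the line $\eta'(p_1)a_1+\eta'(p_2)a_2=0$. Thus $E$ has fibres of dimension at most two over $B_0$, and each component dominates $B_0$. The components correspond to those of the double cover obtained from a square root of $\eta'(p_1)/\eta'(p_2)$. On the space of differentials $\eta$ with ordered zeros, this ratio has a simple zero along $q=p_1$. So the double cover is irreducible.
\end{proof}

\begin{prop}\label{prop:25}
For $(g,d)=(2,5)$ the space $U$ is boundary generated.
\end{prop}

\begin{proof}
Induct on $m$. By Proposition~\ref{prop:base} and induction, $W_2H^2(U_\alpha)=0$ for every $\alpha$. So $W_2H^2(U)\subset\mathcal N^2$ by Lemma~\ref{lem:weights}. By Young's rule and Lemma~\ref{lem:anti}, only the trivial and standard representations of $\Sym_n$ occur in $W_2H^2(U)$. Both have vectors fixed by $\Sym_{n-1}$, so neither occurs by Lemma~\ref{lem:one}.
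\end{proof}

\subsection{Genus at least three}
Throughout this subsection $d\geq5$. We write $\chi_w$ for the class of Proposition~\ref{prop:chi} on a piece of genus two.

Suppose $g=3$ and $m=1$, and let $w=\alpha\beta$ have genus one. Then $S_w$ has three circles $k_\alpha,k_0,k_\beta$. The band of $\alpha$ joins $k_\alpha$ to $k_0$, and the band of $\beta$ joins $k_\beta$ to $k_0$. The curve $k_\alpha$ is a boundary circle of $S_\alpha$ and is non-separating in $S_\beta$. Evaluating on a nodal loop about it gives
\begin{equation}\label{eq:differ}
\chi_\alpha\neq\chi_\beta\quad\text{on }U_{\alpha\beta}.
\end{equation}

\begin{prop}\label{prop:h1high}
For $g\geq3$ we have $H^1_0(U)=0$.
\end{prop}

\begin{proof}
Induct on $n$ and let $u\in H^1_0(U)$. We have $\mathcal N^1=0$ by \eqref{eq:ss} and Lemma~\ref{lem:rows}, so it suffices to show that $u$ vanishes on each $U_\alpha$. This is immediate for $g\geq4$. For $g=3$, restriction to the pieces shows that $\nu(u)$ is a constant $c$, and that $u$ equals $c\chi_\alpha$ on the pieces of genus two. If $m\geq2$, a piece of genus three gives $c=0$. If $m=1$, this follows from \eqref{eq:differ}.
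\end{proof}

\begin{prop}\label{prop:K}
For $g\geq3$ we have $H^2(K^\bullet)=0$.
\end{prop}

\begin{proof}
Let $u\in K^2$ be a cocycle. For $g\geq5$ we have $K^2=0$. For $g=4$ and $g(w)=2$, Lemma~\ref{lem:ext} gives $\gamma$ such that the other faces of $w\gamma$ have genus three. So $\nu(u_w)$, which is constant, is zero, and $u_w=0$. Now let $g=3$.

\emph{Step 1: the function $\nu$.} For every $w$, the function $\nu(u_w)$ is a constant $c(w)$. This is known if $g(w)\geq2$. If $g(w)=1$, Lemma~\ref{lem:ext} shows that it is constant away from any one label, and hence constant. The function $c$ is a cocycle in $E_1^{2,0}$, so $c=\partial b$ by Lemma~\ref{lem:rows}.

We claim that $b$ is constant on merging letters. There are none for $m=1$. For $m\geq3$, the claim follows from Lemma~\ref{lem:graph}(1), since $c$ vanishes on words of genus three.

For $m=2$ it suffices to show that $c(\alpha\beta)=0$ when $\alpha,\beta$ are merging letters with different transpositions. The product of these transpositions does not preserve the two cycles of $\pi$, so some cycle of $\pi_{\alpha\beta}$ meets both. Choose $\gamma$ inside this cycle and merging for $\pi$. Then $S_{\alpha\beta\gamma}$ has genus one and three circles. Its three faces have genus two. Reattaching any two of the bands gives a surface with one circle, so the three bands join three different pairs of circles. The circle $k$ that misses the band of $\gamma$ is thus a boundary circle of $S_{\alpha\beta}$, and is non-separating in $S_{\alpha\gamma}$ and $S_{\beta\gamma}$. Evaluating $\partial u=0$ on a nodal loop about $k$ gives
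$$\tfrac35\big(c(\beta\gamma)-c(\alpha\gamma)\big)+3c(\alpha\beta)=0.$$
Together with $\partial c=0$ this gives $c(\alpha\beta)=0$.

So we may take $b=0$ on merging letters, and subtract from $u$ the coboundary of $(b(\alpha)\chi_\alpha)\in K^1$. Now $\nu(u_w)=0$ for all $w$. Hence $u_w=0$ if $g(w)\geq2$, and $u_w\in H^1(\Mod(S_w))$ if $g(w)=1$. By Proposition~\ref{prop:h1}(1), the cocycle equations hold on the mapping class groups.

\emph{Step 2: the case $m\geq2$.} Let $g(w)=1$, and let $\gamma$ merge a pair of circles other than the two pairs excluded in Lemma~\ref{lem:ext}. The other faces of $w\gamma$ have genus two, so $u_w$ vanishes on every curve in $S_{w\gamma}$. There are $m+2\geq4$ circles, so each one is disjoint from some allowed pair. Hence $u_w=0$.

\emph{Step 3: the case $m=1$.} For $w=\alpha\beta$ of genus one, the only allowed pair is $\{k_\alpha,k_\beta\}$. It gives
$$u_w(k_0)=0,\qquad u_w(k_\alpha)=-u_w(k_\beta)=:y(\alpha\beta).$$
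So $u_w$ is determined by $y(\alpha\beta)$, and it vanishes on non-separating curves. We show that $y$ is constant. The cocycles left after Step 1 then form a space of dimension at most one. By \eqref{eq:differ} this space contains the non-zero coboundary $\partial(\chi_\alpha)$, which completes the proof.

Write $\tau_\alpha$ for the transposition of $\alpha$. The word $\alpha\beta$ has genus one exactly when $\tau_\beta$ lies in a cycle of $\tau_\alpha\pi$, or equivalently when $\tau_\alpha$ lies in a cycle of $\pi\tau_\beta$. Suppose $\tau_\beta$ and $\tau_{\beta'}$ lie in the same cycle of $\tau_\alpha\pi$. The other cycle is a circle of $S_{\alpha\beta\beta'}$. It is the circle $k_\alpha$ of both $S_{\alpha\beta}$ and $S_{\alpha\beta'}$, and is non-separating in $S_{\beta\beta'}$. Evaluating the cocycle equation on it gives $y(\alpha\beta)=y(\alpha\beta')$. In the same way, $y(\alpha\beta)=y(\alpha'\beta)$ if $\tau_\alpha$ and $\tau_{\alpha'}$ lie in the same cycle of $\pi\tau_\beta$.

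These moves allow any change of labels. Let $\pi$ be $a\mapsto a+1$ on $\ZZ/d$ and put $s_j=(j\ j+1)$. The cycles of $\tau_\alpha\pi$ are intervals, so we may replace $\tau_\beta$ by some $s_j$. The permutation $\pi s_j$ fixes $j+1$ and has one other cycle, so we may then replace $\tau_\alpha$ by any $s_i$ with $i\neq j,j+1$. Likewise $s_i\pi$ fixes $i$ and has one other cycle. As $d\geq5$, any two values of $j$ admit a common $i$. Hence $y$ is constant.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on $n$ that $U$ is boundary generated. For $g\leq2$ this is given by Propositions~\ref{prop:base} and~\ref{prop:25}. Let $g\geq3$. By Proposition~\ref{prop:h1high}, $H^1(U)=H^1(\Conf_n)$, which has weight two. By induction and Lemma~\ref{lem:weights}, $W_2H^2(U)\subset\mathcal N^2$. We have $E_2^{3,0}=0$ by Lemma~\ref{lem:rows}, and $E_2^{2,1}=0$ by \eqref{eq:K} and Proposition~\ref{prop:K}. Hence $\mathcal N^2=0$ by \eqref{eq:ss}.
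\end{proof}

A space with a boundary generated finite \'etale cover is itself boundary generated, and Corollary~\ref{cor:main} follows.

\section{On Hurwitz spaces of degree at most four}\label{sec:small}

The following two propositions prove Theorem~\ref{thm:small}.

\begin{prop}
The group $\Pic_\QQ(\HH^o_{0,(2,2)})$ has rank one.
\end{prop}

\begin{proof}
Place the poles at $0$ and $\infty$. The critical points of $f$ are the roots of $z^3f'$, an arbitrary quartic with no term in $z^2$. So $\HH^o_{0,(2,2)}$ is an open subset of the smooth quadric $\{\epsilon_2(x)=0\}\subset\PP^3$. We remove the sections by the planes $x_i=0$ and $x_i=x_j$, which are smooth conics, and the curves $D_{ij}$.

On $D_{12}$ the function $f-t_1$ is a multiple of the square of $(z-x_1)(z-x_2)/z$. Its other critical points are $\pm\sqrt{x_1x_2}$. So $D_{12}$ is the smooth conic cut out by $x_3+x_4=0$. Every removed curve thus has class $(1,1)$, and the Picard group of the complement is $\ZZ^2/(1,1)\cong\ZZ$.
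\end{proof}

For the second statement we use the following theorem of Landesman and Levy~\cite[Theorem 1.3.5]{LL2}. Fix $d$ and $q$, and consider the disjoint union of the spaces $U$ with $n$ branch points, over all $\pi$. There is a constant $r_0$ such that the multiplicity of an irreducible representation of $\Sym_n$ in $H_q$ of this union is unchanged by lengthening the first row of its diagram, once that row is longer than $r_0$. For large $n$, each component contributes the multiplicity in $H_q(\Conf_n)$.

The same stability holds for $\Conf_n$, the number of components is $d!/2$ for $n\geq2d-2$, and $H_q(U)$ surjects onto $H_q(\Conf_n)$. So, after increasing $r_0$, a representation with first row longer than $r_0$ has the same multiplicity in $H_q(U)$ and $H_q(\Conf_n)$.

\begin{prop}
For fixed $d\geq2$ and large $g$, we have $H^q(U)=H^q(\Conf_n)$ for $q\leq2$. In particular $U$ is boundary generated.
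\end{prop}

\begin{proof}
We treat $q=1$ and then $q=2$. In each case there is $g_1$ such that $\mathcal N^q=0$ for $g\geq g_1$. For $q=1$ this is \eqref{eq:ss} and Lemma~\ref{lem:rows}. For $q=2$ the same two results apply once $H^1(U_w)=H^1(\Conf_{n-2})$ for all words $w$ of length two.

Hence $H_q(U)$ is spanned by the images of the groups $H_q(U_w)$ with $|w|=g-g_1$. If two letters of $w$ have the same transposition, their tethers combine to a nodal arc. The half twist along it fixes the monodromy and commutes with $\pi_1(U_w)$, so exchanging the two labels fixes the image of $H_q(U_w)$. Some transposition occurs at least $(g-g_1)/\binom d2$ times in $w$. Therefore every irreducible constituent of $H_q(U)$ has first row at least this long. For large $g$ this exceeds $r_0$, and the claim follows. Finally, $H^q(\Conf_n)$ is pure of weight $2q$.
\end{proof}

\end{document}
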